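# An integral Weil–Deligne model for the moduli space of Langlands parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shotton classified the irreducible components of the moduli space of Langlands parameters modulo $\ell$. He described the space generically along the tame components on which inertia is regular in a Levi subgroup. We describe it at every point, for every $L$-group and every $\ell$ outside an explicit finite set independent of $q$. The model is a single equation in a graded Lie algebra, and it determines the multiplicity of every component. We also extend Shotton's local description to ramified groups and wild parameters, under a regularity condition but with no restriction on $\ell$. Finally, we show that the local property underlying Ihara avoidance fails for $\mathrm{GSp}_6$.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite, with residue field of order $q$. Let ${}^LG=G\rtimes\Gamma$, where $G$ is split connected reductive over $\mathbb Z[1/p]$ and $\Gamma$ is a finite quotient of $W_F$ preserving a split Borel pair. Fix a prime $\ell\ne p$ and put $k=\overline{\mathbb F}_\ell$, $\mathcal O=W(k)$, $d=\dim G$ and $\mathfrak g=\operatorname{Lie}G$.

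Let $\mathfrak X$ be the $\mathcal O$-scheme of $L$-homomorphisms $W_F^0\to{}^LG$, where $W_F^0$ is the discretised Weil group of [DHKM]. For $\rho\in\mathfrak X(k)$, write $R_\rho$ for the completed local ring at $\rho$.

### 1.1. Previous results

Dat, Helm, Kurinczuk and Moss [DHKM] proved that $\mathfrak X$ is flat of pure relative dimension $d$, with reduced generic fibre. The special fibre is reduced for "banal" $\ell$, a condition depending on $q$, but not in general.

Shotton [Sh2, Theorem 2.5 and Corollary 2.7], crediting Helm, classified the irreducible components of the geometric fibres. Fixing the conjugacy class of the restriction to inertia defines a locally closed subset. Its connected components, which we call *strata*, are irreducible. The closures of the strata are exactly the irreducible components. We write $C(\rho)$ for the closure of the stratum containing $\rho$.

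Shotton's local structure theorem [Sh2, Theorem 3.7] assumes that ${}^LG$ is unramified, $G_{\rm der}$ is simply connected and the centre is smooth. It says that the locus of tame parameters with regular inertia is smooth over $(T/\!/W)^{\mathrm{Fr}^{-1}[q]}$. His Theorem 4.2 transports this from standard Levi subgroups at "avoidant" points. For $\mathrm{GL}_n$ this covers a general point of every tame component [Sh1]. For other groups it does not: [Sh2, §5] lists missing components for $U_3$, $\mathrm{GSp}_4$ and $\mathrm{GSp}_6$.

For large $\ell$, Booher, Cotner and Tang [BCT] construct one formally smooth component of $R_\rho$ for every $G$-valued $\rho$. Recently Cotner [Co, §6], in a study of central isogenies of which I have seen only part, generalised several results on tame parameters, including the classification of components. I know of no earlier determination of the local structure at all points, or of the multiplicities of all components, for general groups.

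### 1.2. New results

Write $q=\zeta q_1$ with $\zeta\in\mu_{\ell-1}(\mathbb Z_\ell)$ and $q_1\in1+\ell\mathbb Z_\ell$. Write
$$q_1=1+cN,\qquad c\in\mathbb Z_\ell^\times,\quad N\text{ a power of }\ell .$$
Let $\omega$ be the unramified character with $\omega(\mathrm{Fr})=\zeta$. Theorems A and B use the following hypothesis.

> **(H)** There is a closed embedding ${}^LG\hookrightarrow \mathrm{GL}(V)$ over $\mathbb Z_\ell$ such that $n=\operatorname{rank}V$ satisfies $\ell>n+1$, and the trace form is perfect on $\mathfrak g$.

This excludes finitely many $\ell$ and does not involve $q$. It holds for $\mathrm{GL}_a$ if $\ell>a+1$, and for $\mathrm{GSp}_{2a}$ and the $L$-group of $U_a$ if $\ell>2a+1$.

Under (H), §2 attaches to $\rho$ a parameter $\rho_0$ over $\mathcal O$ whose image is finite of order prime to $\ell$. Put
$$\mathfrak g_i=\{X\in\mathfrak g:\operatorname{Ad}\rho_0(\gamma)X=\omega(\gamma)^iX\text{ for all }\gamma\},\qquad d_0=\operatorname{rank}\mathfrak g_0 .$$
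Let $u$ and $v$ be the unipotent parts of the images under $\rho$ of a tame generator and of Frobenius. Then $e=\log u\in\mathfrak g_1(k)$ and $y=c^{-1}\log v\in\mathfrak g_0(k)$.

In §4 we construct an explicit equivariant coordinate on $G$ along its unipotent locus. Let $[N]$ be the $N$-th power map of $G$ in this coordinate. Modulo $\ell$ it is the matrix power $X\mapsto X^N$.

**Theorem A (local model at every point).** *Assume (H), and let $\rho\in\mathfrak X(k)$ be arbitrary. Let $\Lambda$ be the completed local ring of $\mathfrak g_1\times\mathfrak g_0$ at $(e,y)$, with universal point $(X,Y)$. Then*
$$R_\rho\cong\frac{\Lambda}{\big([Y,X]-[N](X)\big)}[[t_1,\dots,t_{d-d_0}]].$$
*In particular, the special fibre is modelled on the $k$-scheme*
$$Z=\{(X,Y)\in\mathfrak g_1\times\mathfrak g_0:[Y,X]=X^N\}.$$

The equation is linear in the Frobenius variable $Y$, and it is weighted homogeneous modulo $\ell$. For nilpotent $X$ in characteristic zero it reads $[Y,X]=NX$, an infinitesimal Weil–Deligne relation.

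The group $G_0=Z_{G_k}(\rho_0)^\circ$ has finitely many orbits $\Omega$ on the nilpotent cone $\mathcal N_1$ of $\mathfrak g_{1,k}$. In §5 we attach to $\Omega$ the degrees $\kappa_1,\dots,\kappa_r\in\frac12\mathbb Z_{\ge2}$ of the coordinates on its Slodowy slice in $\mathfrak g_1$. We also define polynomials $P_{\Omega,\Omega'}\in\mathbb Q[t]$ as normalised multidegrees of explicit reduced varieties that do not depend on $N$. They satisfy $P_{\Omega,\Omega}=1$, and $P_{\Omega,\Omega'}=0$ unless $\Omega\subset\overline{\Omega'}$. Hence there are unique polynomials $\mu_\Omega$ such that, for every $\Omega$,
$$\sum_{\Omega'}P_{\Omega,\Omega'}(t)\,\mu_{\Omega'}(t)=\prod_{i=1}^r\Big(1+\frac{t-1}{\kappa_i}\Big).\tag{1}$$

**Theorem B (multiplicity of every component).** *Assume (H), and let $\Omega=G_0e$. The multiplicity of $C(\rho)$ in $\mathfrak X_k$ is $\mu_\Omega(N)$. If $\Omega$ is open in $\mathcal N_1$, this equals*
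$$\prod_{i=1}^r\Big(1+\frac{N-1}{\kappa_i}\Big).$$

Now drop (H). Let $F_\infty/F$ be the unramified $\mathbb Z_\ell$-extension and $\rho_\infty$ the restriction of $\rho$ to its absolute Galois group. The deformation functor of $\rho_\infty$ has a hull $R\cong\mathcal O[[x_1,\dots,x_r]]$. Call $\rho$ **$F_\infty$-regular** if the closed point is the only point of $\operatorname{Spec}R/\ell$ at which inertia has finite image.

**Theorem C (finite models).** *Let ${}^LG$ and $\ell\neq p$ be arbitrary.*

1. *If $\rho$ is $F_\infty$-regular, then $R$ is universal, so Frobenius induces an automorphism $\psi$ of $R$. The ring $B=R/(\psi(x_i)-x_i)_i$ is finite flat over $\mathcal O$, and $R_\rho\cong B[[t_1,\dots,t_d]]$.*
2. *All $k$-points described by [Sh2, Theorem 3.7], directly or through [Sh2, Theorem 4.2], are $F_\infty$-regular.*
3. *Under (H), $\rho$ is $F_\infty$-regular if and only if $G_0e$ is open in $\mathcal N_1$. If $v=1$ and this fails, then $R_\rho$ is not a power series ring over any finite $\mathcal O$-algebra.*

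In §7 we compute the multiplicities in Shotton's three missing examples, for every $q$. In §8 we prove the failure of the Ihara avoidance property for $\mathrm{GSp}_6$.

Theorems A and B are not claimed without (H). For non-open orbits, Theorem B gives a finite recursion rather than a closed formula.

**Borrowed ideas.** Rigidifying the prime-to-$\ell$ part of a parameter is standard; see [DHKM, BCT]. Projecting from $\operatorname{End}V$ to obtain logarithms is due to Bardsley and Richardson [BR]. The argument for Lemma 3.1(a) is that of Richardson and Vinberg, and the contracting slices are Slodowy's.

## 2. Reduction to two matrices

A *test ring* is an Artinian local $\mathcal O$-algebra $A$ with residue field $k$. Put $\widehat G(A)=\ker(G(A)\to G(k))$. Finitely generated subrings of $A$ are finite, so a parameter over $A$ has finite image and extends uniquely to $\Pi=\operatorname{Gal}(\overline F/F)$. Thus $R_\rho$ represents the continuous lifts of $\rho:\Pi\to{}^LG(k)$. It is $\mathcal O$-flat and, by excellence, reduced.

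As in [Sh2, §2.1], choose a lift $\sigma$ of a tame generator and a Frobenius lift with $\mathrm{Fr}\,\sigma\,\mathrm{Fr}^{-1}=\sigma^q$. Let $\tau$ and $\phi$ be the pro-$\ell$ parts of $\sigma$ and $\mathrm{Fr}$, and write $\mathrm{Fr}=\phi\phi'$. Let $I'$ be the kernel of $I_F\to\mathbb Z_\ell(1)$. With brackets denoting closed subgroups,
$$\Pi=I'\rtimes\big(\langle\tau\rangle\rtimes(\langle\phi'\rangle\times\langle\phi\rangle)\big),\qquad \phi'\tau\phi'^{-1}=\tau^\zeta,\qquad\phi\tau\phi^{-1}=\tau^{q_1}.\tag{2}$$
The subgroup $\Delta=I'\langle\phi'\rangle$ has pro-order prime to $\ell$. We have $u=\rho(\tau)$ and $v=\rho(\phi)$.

**Assume (H) until the end of §5.** Let $\pi:\operatorname{End}V\to\mathfrak g$ be the orthogonal projection, which is ${}^LG$-equivariant.

Since $\mathrm{GL}_n(\mathbb Q_\ell)$ has no element of order $\ell$, we have $\ell\nmid|\Gamma|$. The Weyl group permutes the weights of $V$ faithfully, so $\ell\nmid|W|$ and $\ell$ is very good for $G$. The truncated series $\log$ and $\exp$ are inverse bijections between the unipotent elements of $G(k)$ and the nilpotent elements of $\mathfrak g(k)$. To see that they land in $\mathfrak g$ and $G$, lift to characteristic zero inside the unipotent radical of a Borel subgroup or its Lie algebra.

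**Lemma 2.1.** *There is an $L$-homomorphism $\rho_0:\Pi\to{}^LG(\mathcal O)$, with finite image of order prime to $\ell$, such that $\rho_0(\tau)=\rho_0(\phi)=1$ and $\rho_0|_\Delta$ lifts $\rho|_\Delta$.*

*Proof.* The group $\rho(\Pi)$ is finite and solvable. The kernel $U$ of its action on the semisimplification of $V_k$ is an $\ell$-group, and $\rho(\Pi)/U$ has no nontrivial normal $\ell$-subgroup.

In such a solvable linear group, an element of order $\ell$ has minimal polynomial of degree at least $\ell-1$, by [HH, Theorem B]. As $n<\ell-1$, the order of $\rho(\Pi)/U$ is prime to $\ell$.

Hence $u,v\in U\subset G(k)$ and $\rho(\Pi)=U\rtimes\rho(\Delta)$. Compose $\rho$ with the projection to $\rho(\Delta)$. Then lift this group to ${}^LG(\mathcal O)$, which is possible because its order is prime to $\ell$. ∎

**Lemma 2.2.** *Let $Q_\rho$ represent the pairs $(g,w)\in G(A)^2$ that lift $(u,v)$ and satisfy, for all $\gamma\in\Pi$,*
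$$\rho_0(\gamma)g\rho_0(\gamma)^{-1}=g^{\omega(\gamma)},\qquad\rho_0(\gamma)w\rho_0(\gamma)^{-1}=w,\qquad wgw^{-1}=g^{q_1}.\tag{3}$$
*Then $R_\rho\cong Q_\rho[[t_1,\dots,t_{d-d_0}]]$. In particular, $Q_\rho$ is reduced and $\mathcal O$-flat.*

*Proof.* The powers make sense because $g$ has $\ell$-power order. By (2), the assignment $\varrho\mapsto(\varrho(\tau),\varrho(\phi))$ identifies the lifts $\varrho$ of $\rho$ satisfying $\varrho|_\Delta=\rho_0|_\Delta$ with the solutions of (3).

Since $H^i(\Delta,\mathfrak g_k)=0$ for $i>0$, the space of lifts of $\rho|_\Delta$ is formally smooth with tangent space $(\mathfrak g/\mathfrak g_0)_k$. Choose a formally smooth closed formal subscheme $\mathcal C\subset\widehat G$ whose tangent space is complementary to $\mathfrak g_0$. Conjugating $\rho_0$ identifies $\mathcal C$ with that space of lifts. Therefore conjugation gives $\mathcal C\times\operatorname{Spf}Q_\rho\cong\operatorname{Spf}R_\rho$. ∎

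## 3. Nilpotent orbits and the scheme $Z$

In this section everything is over $k$. The group $G_0$ is smooth with Lie algebra $\mathfrak g_0$, because $\rho_0(\Pi)$ has order prime to $\ell$.

**Lemma 3.1.**

(a) *For $X\in\mathcal N_1$, the orbit $G_0X$ has tangent space $[\mathfrak g_0,X]$ at $X$ and is open in $\mathfrak g_1\cap\mathrm{GL}(V)X$. In particular, $\mathcal N_1$ has finitely many orbits.*

(b) *For nilpotent $X\in\mathfrak g_i$, there is a cocharacter $\lambda$ of $G_0$ for which $X$ has weight $2$, the centraliser $\mathfrak g^X$ has weights $\ge0$, and $\mathfrak g/[\mathfrak g,X]$ has weights $\le0$.*

(c) *The irreducible components of $Z$ are the closures of the varieties*
$$Z_\Omega=\{(X,Y)\in\Omega\times\mathfrak g_0:[Y,X]=0\}.$$
*They have dimension $d_0$. The $\dim\mathfrak g_1$ equations defining $Z$ are linearly independent.*

*Proof.* (a) Applying $\pi$ and averaging over $\rho_0(\Pi)$ gives $\mathfrak g_1\cap[\operatorname{End}V,X]=[\mathfrak g_0,X]$. Thus
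$$T_X(\mathfrak g_1\cap\mathrm{GL}(V)X)\subset[\mathfrak g_0,X]\subset T_X(G_0X).$$
This proves the first two assertions. Finiteness follows because there are finitely many Jordan types.

(b) We use the following facts in very good characteristic [Ja, §§2, 5]. Cocharacters of $G$ *associated* to $X$ exist, give $X$ weight $2$, and give $\mathfrak g^X$ nonnegative weights. They are unchanged when $X$ is rescaled. They form a torsor under the unipotent radical of $Z_G(X)$.

The group $\rho_0(\Pi)$ preserves the line $kX$, so it acts compatibly on this torsor. Its order is prime to $\ell$, while the unipotent radical is nilpotent of $\ell$-power exponent. Induction along a central series therefore gives a fixed point $\lambda$, which takes values in $G_0$. Finally, the trace form makes $\mathfrak g/[\mathfrak g,X]$ dual to $\mathfrak g^X$.

(c) We have $X^N\in\mathfrak g_1$ for $X\in\mathfrak g_1$, since $\mathfrak g$ is a restricted Lie algebra and $\zeta^N=\zeta$. If $[Y,X]=X^N$, then
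$$\operatorname{tr}X^{N+j}=\operatorname{tr}([Y,X]X^j)=0\qquad(j\ge0).$$
So every nonzero eigenvalue of $X$ has multiplicity divisible by $\ell>n$. Hence $X$ is nilpotent and $X^N=0$.

Thus $Z$ is set-theoretically the union of the $Z_\Omega$. By (a), each is a vector bundle over $\Omega$ of total dimension $d_0$. So $Z$ has codimension $\dim\mathfrak g_1$, which forces its equations to be independent. ∎

## 4. Proof of Theorem A

### 4.1. Two algebraic logarithms

Define conjugation-invariant functions $b_j$ on $\mathrm{GL}(V)$ by
$$\det(1-xg^{-1})=1-\sum_{j=1}^nb_j(g)x^j .$$
The Cayley–Hamilton theorem gives
$$\sum_{j=1}^n b_j(g)g^j=1.\tag{4}$$
For $1\le j\le n$, both $j$ and $(q_1^j-1)/N\equiv jc\pmod\ell$ are units. So we have ${}^LG$-equivariant morphisms $G\to\mathfrak g$ over $\mathbb Z_\ell$,
$$L^\flat(g)=\pi\Big(\sum_j\frac{b_j(g)}j(g^j-1)\Big),\qquad M(w)=\pi\Big(\sum_j\frac{N\,b_j(w)}{q_1^j-1}(w^j-1)\Big).$$
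They vanish at $1$. By (4), the differential of $L^\flat$ at $1$ is the identity. Also $M\equiv c^{-1}L^\flat\pmod\ell$.

**Lemma 4.1.** *Over a field containing $\mathbb Q_\ell$, let $E\in\mathfrak g$ be nilpotent and $h,w\in G$.*

(a) *If $h$ commutes with $E$, then $L^\flat(h\exp E)=L^\flat(h)+E$.*

(b) *If $wEw^{-1}=q_1E$, then $[M(w),E]=NE$.*

*Proof.* (a) The characteristic polynomial of $g_t=h\exp(tE)$ is independent of $t$. By (4),
$$\tfrac{d}{dt}L^\flat(g_t)=\pi\Big(\sum_j b_j(g_t)g_t^jE\Big)=E.$$

(b) We have $[w^j,E]=(q_1^j-1)Ew^j$, and $\pi$ commutes with $\operatorname{ad}E$. Hence $[M(w),E]=\pi\big(NE\sum_jb_j(w)w^j\big)=NE$. ∎

By (a) and lifting to characteristic zero, $L^\flat=\log$ on the unipotent elements of $G(k)$.

For a test ring $A$, let $G^{\rm u}(A)$ be the set of elements with unipotent reduction, and $\mathfrak g^{\rm n}(A)$ the set of elements with nilpotent reduction. For $g\in G^{\rm u}(A)$ put
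$$L(g)=\frac1{\ell-1}\sum_{\xi\in\mu_{\ell-1}(\mathbb Z_\ell)}\xi^{-1}L^\flat(g^\xi).$$
Then $L(g^\xi)=\xi L(g)$ for $\xi\in\mu_{\ell-1}$. These definitions and the next lemma extend to complete local rings by passing to the limit.

**Lemma 4.2.** *The maps $L$ and $M$ are equivariant bijections $G^{\rm u}(A)\to\mathfrak g^{\rm n}(A)$. If $\ell A=0$, then $L(g^\ell)=L(g)^\ell$.*

*Proof.* Replace each exponent $\xi$ by an integer congruent to it modulo $\ell^a$, where $a\geq1$. This gives an equivariant morphism $L^{(a)}:G\to\mathfrak g$ over $\mathbb Z_\ell$. It agrees with $L$ on elements killed by $\ell^a$, and so on all of $G^{\rm u}(A)$ for large $a$. Modulo $\ell$, its differential at $1$ is the identity.

The étale loci of $L^{(a)}$ and $M$ in $G_k$ are open, stable under conjugation, and contain $1$. They therefore contain every unipotent element. On unipotent $k$-points the two maps are $\log$ and $c^{-1}\log$. This proves bijectivity.

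For the last assertion, diagonalise a split maximal torus $T$ over $\mathbb F_\ell$. By equivariance, $L^{(a)}$ maps $T$ into $\mathfrak g^T=\operatorname{Lie}T$. Its diagonal entries there are Laurent polynomials over $\mathbb F_\ell$. So $L^{(a)}(g^\ell)=L^{(a)}(g)^\ell$ on $T$. The conjugates of $T$ are dense in the reduced scheme $G_k$, so this is an identity of morphisms on $G_k$. ∎

Define $[N](X)=L\big(L^{-1}(X)^N\big)$. This map preserves $\mathfrak g_1$, and it equals $X^N$ modulo $\ell$.

### 4.2. Comparison of the equations

Put $X=L(g)$ and $Y=M(w)$. By Lemma 4.2, the first two conditions in (3) say exactly that $X\in\mathfrak g_1$ and $Y\in\mathfrak g_0$. Thus $Q_\rho=\Lambda/J$, where $J$ is generated by the coordinates of
$$\operatorname{Ad}(w)X-L(g^{q_1})\in\mathfrak g_1.$$
Let $J'$ be generated by the coordinates of $[Y,X]-[N](X)$. By Lemma 2.2, it suffices to prove $J=J'$.

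**Step 1: $J'\subset J$, and $(g^N-1)^n=0$ over $Q_\rho$.**

The ring $Q_\rho$ is reduced and $\mathcal O$-flat. So both claims can be checked on points valued in the integers of finite extensions of $\mathcal O[1/\ell]$.

At such a point, $g$ is conjugate to $g^q$ in $\mathrm{GL}(V)$. Its eigenvalues are therefore roots of unity, and they have $\ell$-power order because they reduce to $1$. The map $x\mapsto x^{q_1}$ permutes them. Its orbits have $\ell$-power size at most $n<\ell$, so they are singletons. Hence every eigenvalue satisfies $x^N=1$.

Write the Jordan decomposition over the fraction field as $g=h\exp E$. Then $h^N=1$, which proves the second claim. By continuity, $g^z=h^z\exp(zE)$ for $z\in\mathbb Z_\ell$. So the relation $wgw^{-1}=g^{q_1}$ says that $w$ commutes with $h$ and $wEw^{-1}=q_1E$.

By Lemma 4.1(a),
$$X=\pi(f(h))+E\quad\text{for some polynomial }f,\qquad [N](X)=L(\exp NE)=NE.$$
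By equivariance, $Y=M(w)$ commutes with $h$. Hence $[Y,\pi(f(h))]=\pi[Y,f(h)]=0$. Lemma 4.1(b) now gives $[Y,X]=NE=[N](X)$.

**Step 2: $J=J'$ modulo $\ell$ when $(u,v)=(1,1)$.**

Give the coordinates of $X$ weight $1$ and those of $Y$ weight $N-1$. In $\Lambda/\ell$ we have $g=1+X+O(X^2)$ and $w=1+cY+O(Y^2)$. Also
$$g^{q_1}=g\,\big(1+(g-1)^N\big)^c=g+cX^N+O(X^{N+1}).$$
Since $L$ has identity differential at $1$, it follows that
$$\operatorname{Ad}(w)X-L(g^{q_1})=c\,([Y,X]-X^N)+(\text{terms of weight}>N).$$

By Step 1, the column of generators of $J'$ is a square matrix $\mathsf A$ over $\Lambda/\ell$ times the column of generators of $J$. Compare terms of weight $N$. The linear independence in Lemma 3.1(c) gives $\mathsf A(0)=c^{-1}\cdot\mathrm{id}$. So $\mathsf A$ is invertible.

**Step 3: $J=J'$ modulo $\ell$ in general.**

Let $\mathcal Y\subset G_k^2$ be the closed subscheme defined by $g^{\ell N}=1$ and (3). By Step 1, its completed local ring at $(u,v)$ is $Q_\rho/\ell$. With $\ell^a=\ell N$, we have a $G_0$-equivariant morphism
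$$\Theta=(L^{(a)},M):\mathcal Y\to\mathfrak g_1\times\mathfrak g_0.$$
Let $\mathcal U\subset\mathcal Y$ be the largest open subscheme on which $\Theta$ factors through an étale morphism to $Z$. It is $G_0$-stable. Step 2, applied to the reduction of $\rho_0$, shows that $(1,1)\in\mathcal U$.

Since $u^\ell=1$, the elements $u$ and $v$ commute, so $[y,e]=0$. The cocharacter of Lemma 3.1(b) for $e$ contracts $(e,y)$ to some $(0,y_0)$ with $y_0\in\mathfrak g_0$ nilpotent. The cocharacter for $y_0$ contracts this point to $(0,0)$. Exponentiating, we see that $(1,1)$ lies in the closure of the $G_0$-orbit of $(u,v)$. Hence $(u,v)\in\mathcal U$, which is the assertion.

**Step 4.** The surjection $\Lambda/J'\to\Lambda/J$ is an isomorphism modulo $\ell$, and its target is $\mathcal O$-flat. Its kernel $K$ therefore satisfies $K=\ell K$. By Nakayama's lemma, $K=0$. This proves Theorem A. ∎

## 5. Proof of Theorem B

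We work over $k$.

### 5.1. Passage to $Z$

Let $m_\Omega$ be the multiplicity of $\overline{Z_\Omega}$ in $Z$. We claim that $C(\rho)$ has multiplicity $m_\Omega$ for $\Omega=G_0e$.

A point $(g,w)$ of $\mathcal Y$ defines a parameter. It equals $\rho_0$ on wild inertia and sends $\sigma$ to $g\rho_0(\sigma)$ and $\mathrm{Fr}$ to $w\rho_0(\mathrm{Fr})$. Conjugation gives a morphism $G\times\mathcal Y\to\mathfrak X_k$. This morphism is smooth at $(1,u,v)$, by the proof of Lemma 2.2 and the decomposition $\widehat G=\mathcal C\times\widehat G_0$.

Let $\mathcal D$ be the connected component of $\mathcal U\cap\Theta^{-1}(Z_\Omega)$ through $(u,v)$. It is étale over the smooth variety $Z_\Omega$. So it is dense in an irreducible component of $\mathcal Y$ of multiplicity $m_\Omega$.

On $\mathcal D$, the element $g=\exp X$ is $G_0$-conjugate to $u$. Hence $G\times\mathcal D$ maps into the stratum of $\rho$. Smooth morphisms send generic points to generic points and preserve the lengths of their local rings. This proves the claim.

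### 5.2. Slices

For each orbit $\Omega$, fix $e\in\Omega$ and $\lambda$ as in Lemma 3.1(b). Put $\mathfrak z=\mathfrak g_0^e$ and choose $\lambda$-stable decompositions
$$\mathfrak g_0=\mathfrak z\oplus\mathfrak a,\qquad\mathfrak g_1=[\mathfrak g_0,e]\oplus\mathfrak v.$$
The slice is $S=e+\mathfrak v$. If $-j_1,\dots,-j_r\le0$ are the weights of $\lambda$ on $\mathfrak v$, define
$$\kappa_i=1+j_i/2 .$$

The torus $\mathbb T=\mathbb G_m^2$ acts by
$$(s_1,s_2)(X,Y)=\big(s_1^2\operatorname{Ad}\lambda(s_1)^{-1}X,\ s_2\operatorname{Ad}\lambda(s_1)^{-1}Y\big).$$
It contracts $S$ to $e$. It preserves every $Z_{\Omega'}$, since nilpotent orbits are cones by Lemma 3.1(b).

The map $\mathfrak a\oplus\mathfrak v\to\mathfrak g_1$, $(Y,x)\mapsto[Y,X]+x$, is bijective for $X=e$. By contraction it is bijective for all $X\in S$. Let $p_X:\mathfrak g_1\to\mathfrak v$ be the resulting projection. There are two consequences.

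* The map $G_0\times S\to\mathfrak g_1$ is smooth. So is its base change $G_0\times Z_S\to Z$, where $Z_S=Z\cap(S\times\mathfrak g_0)$. The set $S\cap\Omega$ is finite and $\mathbb T$-stable, so it equals $\{e\}$.
* Projection along $\mathfrak a$ identifies $Z_S$ with
$$\{(X,Y)\in S\times\mathfrak z:\ p_X([Y,X]-X^N)=0\}.\tag{5}$$

Let $D_{\Omega'}\subset S\times\mathfrak z$ be the reduced closure of
$$\{(X,Y):X\in S\cap\Omega',\ p_X[Y,X]=0\}.$$
It is empty unless $\Omega\subset\overline{\Omega'}$, and otherwise has pure codimension $r$. We have $D_\Omega=\{e\}\times\mathfrak z$. Smooth pullback gives an equality of cycles
$$[Z_S]=\sum_{\Omega'}m_{\Omega'}[D_{\Omega'}].\tag{6}$$

### 5.3. Multidegrees

A torus-stable cycle of codimension $r$ in a representation has an equivariant class, or multidegree, in the $r$-th symmetric power of the character group [EG]. This class is additive and compatible with restriction to subtori. For a complete intersection of homogeneous equations it is the product of their degrees.

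Regard $S\times\mathfrak z$ as a representation of $\mathbb T$ with origin $(e,0)$. Evaluate classes by sending the character $s_1$ to $\frac12$ and the character $s_2$ to $t-1$. The coordinates on $S$ then have degrees $\kappa_i$. Those on the weight $j$ part of $\mathfrak z$ have degree $t-1-j/2$. Define
$$P_{\Omega,\Omega'}(t)=\frac{\operatorname{mdeg}D_{\Omega'}}{\kappa_1\cdots\kappa_r}.$$

Setting $t=N$ amounts to restricting to the subtorus $s_2=s_1^{2(N-1)}$. For this subtorus, the $r$ equations in (5) are homogeneous of degrees $\kappa_i+N-1$. Taking multidegrees in (6) gives
$$\prod_i\Big(1+\frac{N-1}{\kappa_i}\Big)=\sum_{\Omega'}P_{\Omega,\Omega'}(N)\,m_{\Omega'}.$$
This is the unitriangular system (1) at $t=N$, so $m_\Omega=\mu_\Omega(N)$. If $\Omega$ is open in $\mathcal N_1$, only $\Omega'=\Omega$ contributes. ∎

## 6. Proof of Theorem C

We no longer assume (H). Put $\Pi_\infty=I'\rtimes(\langle\tau\rangle\rtimes\langle\phi'\rangle)$, so that $\Pi=\Pi_\infty\rtimes\langle\phi\rangle$. Let $\mathrm{Lift}$ be the functor of lifts of $\rho_\infty$, and put $\mathrm{Def}=\mathrm{Lift}/\widehat G$.

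A Sylow $\ell$-subgroup of $\Pi_\infty$ is $\mathbb Z_\ell$. So $H^2(\Pi_\infty,\mathfrak g_k)=0$ and $\mathrm{Lift}$ is formally smooth. Choose a formally smooth closed formal subscheme $\mathcal S=\operatorname{Spf}R\subset\mathrm{Lift}$ whose tangent space maps isomorphically to $H^1(\Pi_\infty,\mathfrak g_k)$. Then $\widehat G\times\mathcal S\to\mathrm{Lift}$ is formally smooth, and $R$ is a hull.

Write $\varrho_x$ for the lift given by $x\in\mathcal S$. Fix a faithful representation of ${}^LG$. Let $\chi_i\in\mathfrak m_R$ be the non-leading coefficients of the characteristic polynomial of $\varrho(\tau)-1$, where $\varrho$ is the lift over $R$. In characteristic $\ell$, inertia has finite image exactly when $\varrho(\tau)$ is unipotent. So $\rho$ is $F_\infty$-regular exactly when $R/(\ell,\chi_i)_i$ is Artinian.

### Part 1

By regularity, $R$ is finite over the closed $\mathcal O$-subalgebra $R_0$ generated by the $\chi_i$. Consider
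$$\mathcal T=\{(h,x,x')\in\widehat G\times\mathcal S\times\mathcal S:h\varrho_xh^{-1}=\varrho_{x'}\}.$$
The projection to $x'$ is formally smooth and has the section $(1,x',x')$. So $\mathcal T=\operatorname{Spf}R[[z_1,\dots,z_s]]$, with the section given by $z=0$.

The projection to $x$ gives a homomorphism $\beta:R\to R[[z]]$. It is the identity on $R_0$ and the identity modulo $(z)$. For $f\in R$, the element $\beta(f)$ is integral over $R_0$. A power series over a domain that is algebraic over that domain is constant. Hence $\beta(f)=f$.

Thus $x=x'$ on $\mathcal T$. It follows that $\mathcal S\to\mathrm{Def}$ is an isomorphism. It also follows that $\mathcal T$ is the centraliser of $\varrho_x$ in $\widehat G$, so this centraliser is formally smooth over $\mathcal S$.

Frobenius acts on $\mathrm{Def}$ by $\varrho\mapsto\Phi^{-1}\varrho(\phi\,\cdot\,\phi^{-1})\Phi$, where $\Phi$ is any lift of $\rho(\phi)$. A lift of $\rho_\infty$ extends to a lift of $\rho$ exactly when its class is fixed. We obtain a map $\operatorname{Spf}R_\rho\to\operatorname{Spf}B$, and we claim that it is formally smooth.

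Let $A'\to A$ be a surjection of test rings. Let $(\varrho,\Phi)$ be a lift of $\rho$ over $A$, where $\Phi$ is the image of $\phi$. Suppose given a fixed class over $A'$ lifting the class of $\varrho$. Represent it by some $\varrho'$ lifting $\varrho$, and extend this to a lift $(\varrho',\Phi')$ of $\rho$. Over $A$, the element $\Phi'^{-1}\Phi\in\widehat G(A)$ centralises $\varrho$. Lift it to an element $h$ centralising $\varrho'$. Then $(\varrho',\Phi'h)$ lifts $(\varrho,\Phi)$, which proves the claim.

So $R_\rho$ is a power series ring over $B$, and $B$ is $\mathcal O$-flat. Let $\mathfrak p$ be a prime of $B$ containing $\ell$. Over $B/\mathfrak p$, the matrix $\varrho(\tau)$ is conjugate to its $q$-th power, so its eigenvalues are roots of unity. The $\chi_i$ then lie in $k$, and hence vanish. By regularity, $\mathfrak p$ is maximal. Thus $B$ is finite over $\mathcal O$. The number of variables is $d$ because $\dim R_\rho=d+1$.

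### Part 2

In the setting of [Sh2, Theorem 3.7], put $\Sigma=\rho(\sigma)$. Restriction embeds $H^1(\Pi_\infty,\mathfrak g_k)$ in
$$H^1(I_F,\mathfrak g_k)=\mathfrak g_k/(\operatorname{Ad}\Sigma-1)\mathfrak g_k.$$
The Steinberg map $\mathrm{Ch}:G\to G/\!/G$ is smooth at $\Sigma$, and both $G/\!/G$ and $Z_G(\Sigma)$ are smooth of dimension $\operatorname{rank}G$ [Sh2, Theorem 3.2, Proposition 3.3]. So $d\mathrm{Ch}$ is injective on this quotient.

Hence $x\mapsto\mathrm{Ch}(\varrho_x(\sigma))$ is a closed immersion of $\mathcal S$ into the completion of $G/\!/G$. Modulo a prime of $R/\ell$ at which inertia has finite image, this map is constant. Such a prime is therefore maximal.

Next suppose that $\rho$ is an avoidant point of a standard Levi subgroup with Lie algebra $\mathfrak m$. By the definition in [Sh2, §4], $q$ is not an eigenvalue of Frobenius on the invariant complement $\mathfrak m'$ of $\mathfrak m_k$. The group $H^1(\Pi_\infty,\mathfrak m')$ is the $\zeta$-eigenspace of $\phi'$ on $\mathfrak m'^{I'}/(\tau-1)$, so it vanishes. A choice of $\mathcal S$ for the Levi subgroup is thus also one for ${}^LG$, and regularity is inherited.

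### Part 3

Assume (H). By the proof of Lemma 2.2 and by Lemma 4.2, $\mathrm{Def}$ is the functor of lifts of $e$ in $\mathfrak g_1$, modulo the centraliser of $\rho_0$ in $\widehat G$. So we may take $\mathcal S_k$ to be the completion of $S$ at $e$.

The identity $L(g^\ell)=L(g)^\ell$ shows that, at a prime of $R/\ell$, the element $g$ is unipotent exactly when $X$ is nilpotent. Thus regularity means that $e$ is isolated in $S\cap\mathcal N_1$. As $G_0\times S\to\mathfrak g_1$ is smooth, this holds exactly when $G_0e$ is open in $\mathcal N_1$.

If $G_0e$ is not open, then $e$ lies in the closure of another orbit. So $(e,0)$ lies on at least two components of $Z$. When $v=1$, Theorem A shows that $R_\rho/\ell$ has at least two minimal primes. It is then not a power series ring over an Artinian local ring. ∎

**Remark (pseudo-Levi subgroups).** Shotton asks in [Sh2, Remark 5.1] for a general picture involving pseudo-Levi subgroups when $q\equiv1\pmod\ell$. Assume (H), $\Gamma=1$, and that $\rho$ is tame with $\rho(\sigma)$ unipotent. Then $G_0$ is the connected centraliser of the semisimple part of Frobenius, which is a pseudo-Levi subgroup. The equations (3) are the tame parameter equations for its lift to $\mathcal O$. So $R_\rho$ is a power series ring over a lifting ring for that subgroup. Moreover, $\rho$ is $F_\infty$-regular exactly when $u$ is regular in $G_0$.

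## 7. Shotton's three missing examples

Take a homomorphism $\mathrm{SL}_2\to G_k$, with nilpotent element $e$ and cocharacter $\lambda$. Let $a\in G(k)\rtimes\mathrm{Fr}$ be semisimple and centralise it. Define a tame parameter by $\rho(\sigma)=\exp e$ and $\rho(\mathrm{Fr})=\lambda(q^{1/2})a$. We treat three cases from [Sh2, §§5.3–5.5].

* **Unramified $U_3$.** Here $e$ has Jordan type $(2,1)$, and $a$ acts by $X\mapsto-\beta X^{\mathsf T}\beta^{-1}$ with $\beta=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\oplus(1)$.
* **$\mathrm{GSp}_4$, component $C_{2B}$.** Here $e$ has type $(2,2)$, and $a$ is a reflection in the group $\mathrm O_2$ centralising $\mathrm{SL}_2$.
* **$\mathrm{GSp}_6$.** Here $e$ has the distinguished type $(4,2)$, and $a=1$.

**Theorem D.** *Assume $\ell\ge11$, or $\ell\ge7$ for $\mathrm{GSp}_4$. Let $m$ be the order of $q$ modulo $\ell$. The multiplicity of $C(\rho)$ is given by the table, and is $1$ for all other $m$.*

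| $m$ | $U_3$ | $\mathrm{GSp}_4$ | $\mathrm{GSp}_6$ |
|---|---|---|---|
| 1 | $(N+1)/2$ | $N(N+1)^2/4$ | $N(N+1)^2(N+3)/8$ |
| 2 | $N(N+1)$ | $3(N+1)/2$ | $(N+1)(N+3)/2$ |
| 3 | $1$ | $1$ | $(N+2)/3$ |
| 4 | $1$ | $(N+1)/2$ | $(N+3)/4$ |
| 6 | $(2N+1)/3$ | $1$ | $1$ |

*Proof.* Label an irreducible $\mathrm{SL}_2$-summand of $\mathfrak g$ by $(\kappa,\alpha)$ if its highest weight is $2\kappa-2$ and $a$ acts on it by $\alpha$. It contributes a coordinate of degree $\kappa$ to $S$ when $\alpha=q^\kappa$. It contributes a coordinate of degree $t-\kappa$ to $\mathfrak z$ when $\alpha=q^{1-\kappa}$. The Clebsch–Gordan rule gives the labels:

* $U_3$: $(1,-1),(1,-1),(\frac32,\sqrt{-1}),(\frac32,-\sqrt{-1}),(2,1)$.
* $\mathrm{GSp}_4$: $(1,1),(1,-1),(2,1),(2,1),(2,-1)$.
* $\mathrm{GSp}_6$: $\kappa=1,2,2,2,3,4$, all with $\alpha=1$.

In each case $e$ is subregular. By Lemma 3.1(a), every nilpotent $X\ne e$ in $S$ is therefore regular in $\mathfrak g$. Traces below are taken in the standard representation of $G$.

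**The case $m=2$.** The cone $\mathcal N_1$ is cut out by $\operatorname{tr}X^i$ for $i\in I$, where $I=\{1,2,3\}$, $\{2,4\}$ and $\{2,4,6\}$ respectively.

At a regular nilpotent $X$, the powers $X^{i-1}$ for $i\in I$ are independent elements of $\mathfrak g_1$. The trace form is perfect on $\mathfrak g_1$, so these equations have independent differentials at $X$. Consequently each regular orbit is open with slice degrees $I$. Also $\dim S=|I|+1$, so $S\cap\mathcal N_1$ is a generically reduced complete intersection curve.

The space $\mathfrak z$ is the sum of its part central in $\mathfrak g$ and one line. This line has label $\kappa_0=\frac32$, $2$ and $3$ respectively. By dimension, the union of the $D_{\Omega'}$ with $\Omega'\neq\Omega$ is the product of the curve with the central part. Its multidegree at $t=N$ is $(N-\kappa_0)\prod_{i\in I}i$. Hence
$$\mu_\Omega(N)=\frac{\prod_{i=1}^r(N-1+\kappa_i)-(N-\kappa_0)\prod_{i\in I}(N-1+i)}{\kappa_1\cdots\kappa_r}.$$
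The slice degrees are $(1,1,\frac32,2)$, $(1,2,2)$ and $(2,2,2,4)$. Substitution gives the second row.

**The case $\mathrm{GSp}_6$, $m=1$.** Since $1,e,e^3$ are independent, the functions $\operatorname{tr}X$, $\operatorname{tr}X^2$, $\operatorname{tr}X^4$ are part of a homogeneous coordinate system on $S$. Let $x_1,x_2,z$ be the remaining coordinates, of degrees $2,2,3$.

Then $S\cap\mathcal N_1$ is a surface $h=0$ of degree $6$ in these three coordinates. It is smooth away from the origin, because $1,X,X^3,X^5$ are independent for regular nilpotent $X$. So we may write $h=z^2+f(x_1,x_2)$, with $f$ a cubic without repeated factors.

Choose $\mathfrak a=\mathfrak v^\perp$, so that $\mathfrak z\cong\mathfrak v^*$. Since $\mathfrak g^X=[\mathfrak g,X]^\perp$, the variety $D_{\rm reg}$ is the conormal variety of this surface in $S$. The three trace coordinates cancel in $P_{\Omega,\rm reg}$. Therefore $12P_{\Omega,\rm reg}$ is the multidegree of the conormal variety $D$ of the surface in $\mathbb A^3$.

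Let $\eta_1,\eta_2,\eta_3$ be the dual coordinates, of degrees $N-2,N-2,N-3$. Write $f_i=\partial f/\partial x_i$. The complete intersection
$$h=0,\qquad 2z\eta_1-f_1\eta_3=0,\qquad 2z\eta_2-f_2\eta_3=0$$
has multidegree $6(N+1)^2$. Its cycle has three parts.

* The variety $D$ occurs with multiplicity $1$.
* The locus $\{z=\eta_3=f=0\}$ occurs with multiplicity $1$. Its multidegree is $18(N-3)$.
* The fibre over the origin has multidegree $12$. For generic $\eta$, the ideal there has generators with initial forms $h$, $z$ and $\eta_2f_1-\eta_1f_2$. These form a regular sequence, so the multiplicity is $6\cdot3\cdot4/12=6$.

Thus $P_{\Omega,\rm reg}(N)=\big(6(N+1)^2-18(N-3)-72\big)/12=(N-2)(N+1)/2$. The regular orbit has degrees $1,2,4,6$, so
$$\mu_\Omega(N)=\frac{N(N+1)^3(N+2)(N+3)}{96}-\frac{(N-2)(N+1)}2\cdot\frac{N(N+1)(N+3)(N+5)}{48}.$$
This equals $N(N+1)^2(N+3)/8$.

**The remaining cases.** Here $\Omega$ is open, so the product formula applies. For $m=1$ and the first two groups, $e$ is regular in $\mathfrak g_0$. For $\mathrm{GSp}_6$ and $m=3$, the slice is the $z$-axis above, which meets the nilpotent cone only at $e$. In all other cases $\mathfrak z$ is central, so $\Omega$ has maximal dimension. ∎

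## 8. Failure of the Ihara avoidance property for $\mathrm{GSp}_6$

Let $q\equiv1\pmod\ell$. Taylor's Ihara avoidance method [Ta, §3] uses the following property of the unipotently ramified lifts of the trivial representation: each component of the special fibre lies in a *unique* component of the total space. This holds for $\mathrm{GL}_n$, and the method was extended to $\mathrm{GSp}_4$ in [BCGP, §7.4]. Shotton raises the case of $\mathrm{GSp}_6$ in [Sh2, Remark 5.2].

**Theorem E.** *Let $G=\mathrm{GSp}_6$, $\ell\ge7$ and $q\equiv1\pmod\ell$. Let $C$ be the component of $\mathfrak X_k$ defined in §7; it contains the trivial parameter. Then $C$ lies in the closures of two distinct components of the generic fibre, on which inertia is unipotent of generic types $(6)$ and $(4,2)$. In particular, the property above fails.*

*Proof.* We construct one point of $C$ with lifts of both types, and then show that it lies on no other component.

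*A filtration.* Let $V$ have $\mathcal O$-basis $w_0,\dots,w_5$ and symplectic form $\langle w_i,w_j\rangle=(-1)^i\delta_{i+j,5}$. Define $X,Y\in\mathfrak{sp}(V)$ by $Xw_i=w_{i+1}$, with $w_6=0$, and $Yw_i=(i-\frac52)w_i$. Then $[Y,X]=X$. The vectors
$$b=w_0+2w_2-2w_4,\qquad Xb=w_1+2w_3-2w_5,\qquad Yb=-\tfrac52w_0-w_2-3w_4$$
are pairwise orthogonal and independent modulo $\ell$. So we have a self-dual filtration by direct summands
$$V_0=\mathcal Ob,\qquad V_1=\mathcal Ob+\mathcal OXb+\mathcal OYb,\qquad V_2=b^\perp,\qquad V_3=V.$$

Both $X$ and $Y$ send $V_i$ into $V_{i+1}$. They induce commuting operators $X_0,Y_0\in\mathfrak{sp}(\operatorname{gr}V)$ of degree $1$. Direct calculation gives
$$f(\alpha,\beta):=\langle b,(\alpha X+\beta Y)^3b\rangle=4\alpha^3-48\alpha\beta^2.$$
Modulo $\ell$, we have $f(1,0)\ne0$, and $\partial f/\partial\alpha$ is a nondegenerate quadratic form. So $X_0^3\ne0$ and $X_0:\operatorname{gr}_1\to\operatorname{gr}_2$ is bijective. Thus $X_0$ has type $(4,2)$ in both fibres.

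Moreover $f$ has no repeated root modulo $\ell$. If $(\alpha X_0+\beta Y_0)^2$ vanished, both partial derivatives of $f$ would vanish at $(\alpha,\beta)$. Hence
$$(\alpha X_0+\beta Y_0)^2\ne0\quad\text{for all }(\alpha:\beta)\in\mathbb P^1(k).\tag{7}$$

*Two lifts.* Write tame parameters as pairs (image of $\sigma$, image of $\mathrm{Fr}$). Put $\bar\rho=(\exp X_0,\exp Y_0)$ over $k$. The path $(\exp X_0,\exp tY_0)$ shows that $\bar\rho$ lies in the stratum of $C$.

One lift of $\bar\rho$ is $(\exp X_0,\ q^{\deg}\exp Y_0)$ on $\operatorname{gr}V$, where $q^{\deg}$ acts by $q^i$ on $\operatorname{gr}_i$. It has type $(4,2)$.

For the other, put $\epsilon=\log q\neq0$ and $V'=\sum_i\epsilon^iV_i$, with the perfect form $\epsilon^{-3}\langle\ ,\ \rangle$. The operators $\epsilon X$ and $\epsilon Y$ preserve $V'$. They reduce to $X_0$ and $Y_0$ under the symplectic isomorphism $V'/\ell\cong\operatorname{gr}V/\ell$.

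By Cayley–Hamilton, $(\epsilon Y)^6\in\ell^2\operatorname{End}V'$. Since $v_\ell(i!)\le\lfloor i/6\rfloor$, the series $\exp(\epsilon Y)$ converges in $\operatorname{End}V'$ and reduces to $\exp Y_0$. It conjugates $X$ to $qX$. So $(\exp\epsilon X,\exp\epsilon Y)$ is a lift of $\bar\rho$ of type $(6)$.

*No other component contains $\bar\rho$.* A stratum is closed in the locus of its inertial type. So any other component through $\bar\rho$ has regular unipotent type.

A point in the stratum of such a component has the form $(\exp X',z\exp Y')$, with $z$ scalar and $Y'=a_1X'+a_3X'^3+a_5X'^5$. Then $(Y'-a_1X')^2=0$.

Now consider all pairs $(\exp X',z\exp Y')$ with $X',Y'$ nilpotent and $(\alpha X'+\beta Y')^2=0$ for some $(\alpha:\beta)$. They form a closed set, because $\mathbb P^1$ is proper. This set contains every component of regular unipotent type. By (7), it does not contain $\bar\rho$.

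*Conclusion.* Each of our two lifts lies in a stratum of the generic fibre, of the stated type. The closure in $\mathfrak X$ of the corresponding component has special fibre of pure dimension $d$. This special fibre is therefore a union of components of $\mathfrak X_k$. It contains $\bar\rho$, so it contains $C$. ∎
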